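\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TTT}{\mathbb{T}^3}
\newcommand{\RRR}{\mathbb{R}^3}
\newcommand{\ZZZ}{\mathbb{Z}^3}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Ergodicity of conservative diffeomorphisms homotopic to Anosov on $\TTT$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a volume preserving diffeomorphism of $\TTT$ which has a dominated splitting and is homotopic to a linear Anosov automorphism is transitive if it is $C^1$, and ergodic if it is sufficiently smooth. No condition is placed on the homotopy.
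\end{abstract}

\maketitle

\section{Introduction}

In dimension three, the ergodicity of conservative diffeomorphisms with a strongly partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ is by now well understood (see \cite{Fe} for a recent account). In the homotopy class of an Anosov automorphism, Gan and Shi \cite{GS}, completing work of Hammerlindl and Ures \cite{HU}, showed that all such $C^{1+}$ diffeomorphisms are ergodic. Much less is known when there is only a dominated splitting into two bundles.

Andersson and Gan \cite{AG} asked whether a dominated splitting is enough for ergodicity in these homotopy classes, provided that the diffeomorphism is sufficiently smooth. They proved transitivity for $C^{1+}$ diffeomorphisms that can be joined to the automorphism through weakly partially hyperbolic maps, and they expected the same in class $C^1$. To our knowledge, theirs is still the best general result in this setting. Here we answer their question affirmatively. We also prove transitivity in class $C^1$. Neither result assumes anything about the homotopy.

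There are two main obstacles. The first is that the two dimensional bundle is not known to be integrable. Potrie \cite{Po} proved that it is integrable if some foliation is transverse to the strong bundle. The path in \cite{AG} serves to provide such a foliation, whose existence in general is \cite[Question 6.2]{HP}. We start from a foliation with finitely many holes, in the manner of Thurston \cite{Th}, and use the dynamics to shrink the holes and move them wherever we like. This resembles the transport of non-integrability along leaves in \cite{ET}. Novikov's theorem then applies, as it does in \cite{BBI}.

The second obstacle is the lack of center bunching, on which the Hopf argument of Pugh and Shub \cite{PS} and Burns and Wilkinson \cite{BW} depends. Like them, we use dynamically defined density points. We control them by polynomial approximation after rescaling, an idea that goes back to Yomdin \cite{Yo}.

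This last step is the only one that needs more than two derivatives. The number that it needs depends on the diffeomorphism, and we do not know whether ergodicity always holds in class $C^2$. In particular, we do not recover the low regularity cases of \cite{GS}.

\section{The results}

A diffeomorphism $f$ of $\TTT$ has a \emph{dominated splitting} if there is a continuous invariant splitting $T\TTT=E\oplus F$ into non-zero bundles, and some $n\geq1$, such that $\|Df^n|_{E_x}\|\,\|(Df^n|_{F_x})^{-1}\|<1/2$ for every $x$. One of the two bundles is a line bundle. If $f$ is $C^2$, both bundles are H\"older continuous. We write $m$ for Lebesgue measure.

\begin{theorem}\label{ergodic}
Let $f:\TTT\to\TTT$ be a volume preserving $C^\infty$ diffeomorphism with a dominated splitting, homotopic to a linear Anosov automorphism. Then $f$ is ergodic, and it has the Kolmogorov property.

It is enough that $f$ be $C^r$ for an integer $r>1+3/\alpha$, where $\alpha\leq1$ is a H\"older exponent of the line bundle in the splitting.
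\end{theorem}

The hypotheses are open, so these diffeomorphisms are stably ergodic among smooth conservative ones.

\begin{theorem}\label{transitive}
Let $f:\TTT\to\TTT$ be a volume preserving $C^1$ diffeomorphism with a dominated splitting, homotopic to a linear Anosov automorphism. Then $f$ is transitive.
\end{theorem}

Replacing $f$ by $f^{-1}$ if necessary, we assume that $\dim E=1$. Since volume is preserved, domination forces $Df$ to contract $E$ and to expand area in $F$, uniformly. We therefore write the splitting as $E^s\oplus E^{cu}$. The stable space of the automorphism may have dimension one or two. Both theorems rest on the next one.

\begin{theorem}\label{coherent}
Let $f$ be as in Theorem \ref{transitive}. Then $E^{cu}$ is tangent to an invariant foliation. In the universal cover, each of its leaves meets each strong stable leaf exactly once.
\end{theorem}

\section{Some preliminaries}

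We use the same letters for objects on $\TTT$ and for their lifts to $\RRR$. The letters $C$ and $c$ denote positive constants which may change from line to line.

Let $A$ be the hyperbolic matrix induced by $f$. No power of $A$ has a rational eigenvalue. Hence every power has simple eigenvalues and no non-trivial proper rational invariant subspace. If $\phi$ is a real eigenfunctional of $A$, then
\begin{equation}\label{liouville}
|\phi(a)|\geq c|a|^{-2}\qquad\text{for all } a\in\ZZZ\setminus\{0\}.
\end{equation}
Indeed, after scaling $\phi$, the product of the three Galois conjugates of $\phi(a)$ is a non-zero integer.

\begin{theorem}[Franks \cite{Fr}]
There is a continuous map $H:\RRR\to\RRR$, commuting with integer translations, such that $H\circ f=A\circ H$.
\end{theorem}

The map $H$ is at bounded distance from the identity. It sends stable and unstable manifolds of $f$ into those of $A$.

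The bundle $E^s$ is tangent to an invariant foliation, whose leaves $W^s(x)$ we call \emph{stable leaves}. A set is \emph{saturated} if it is a union of stable leaves. If $f$ is $C^2$, then holonomies of bounded length between uniformly transverse $C^1$ discs are absolutely continuous, with bounded Jacobian \cite{BrP}.

It suffices to prove our theorems for an iterate of a lift of $f$ to a cover $\RRR/k\ZZZ$. (The foliation in Theorem \ref{coherent} will be defined by $H$ and an eigenfunctional of $A$, so it descends.) We may thus assume that $E^s$ has an invariant orientation, that the real eigenvalues of $A$ are positive, and that
\begin{equation}\label{domination}
\|Df|_{E^s}\|\leq\mu\leq\theta\,\|(Df|_{E^{cu}})^{-1}\|^{-1}
\end{equation}
for a smooth function $\mu:\TTT\to(0,1)$ and a constant $\theta<1$. Put $\mu_n=\prod_{k=0}^{n-1}\mu\circ f^k$.

Our two dimensional foliations are $C^0$, with $C^1$ leaves tangent to a continuous plane field. We use Novikov's theorem in its topological form.

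\begin{theorem}[Novikov, Solodov \cite{So}; see also {\cite[Chapter 9]{CC}}]\label{novikov}
If a transversely oriented $C^0$ foliation by surfaces of a closed oriented $3$-manifold has a null-homotopic closed transversal, then it has a Reeb component.
\end{theorem}

When $f$ is $C^r$ with $r\geq2$, we use Pesin theory as presented in \cite{BP}. Almost every point $x$ has Lyapunov exponents $\lambda^s<\lambda^c\leq\lambda^u$ with sum zero, and $C^r$ stable and unstable manifolds $W^-(x)\supset W^s(x)$ and $W^+(x)$. We have $W^-(x)=W^s(x)$ when $\lambda^c\geq0$. On Pesin blocks the local manifolds vary continuously and form absolutely continuous laminations. The holonomy between two parallel transverse planes has a Jacobian that tends uniformly to $1$ as the planes approach each other.

\begin{theorem}[Pesin; Ledrappier and Young {\cite[Theorem B]{LY}}]\label{pinsker}
Let $f$ be $C^2$. Modulo null sets, the $\sigma$-algebra of unions of manifolds $W^+$ and the $\sigma$-algebra of unions of manifolds $W^-$ both equal the Pinsker $\sigma$-algebra.
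\end{theorem}

\section{Foliations with holes}

Write vectors as $v=v^s+v^{cu}$. A piecewise $C^1$ curve is \emph{rising} if its velocity has positive $E^s$ component, and \emph{steep} if moreover $|v^{cu}|\leq|v^s|$. The \emph{slope} of a plane is the maximum of $|v^s|/|v^{cu}|$ on it. The goal of this section is to show that no closed curve in $\RRR$ is rising.

Fix a smooth vector field $Y$ with $Y^s$ positive and $|Y^{cu}|\leq|Y^s|/2$. Let $Y_n=(f^{-n})_*Y$. Its direction converges uniformly to $E^s$.

\begin{lemma}\label{steep}
Every $x\in\TTT$ lies on a closed steep curve.
\end{lemma}

\begin{proof}
Let $D$ be a small flat disc centered at $x$ and parallel to $E^{cu}(x)$. The slope of $f^n(D)$ tends to zero and its area tends to infinity. Covering $\TTT$ by finitely many flow boxes of $Y$, we see that for large $n$ some orbit segment of $Y$ joins two distinct points of $f^n(D)$. Its preimage is an orbit segment of $Y_n$ from $D$ to $D$. This segment must leave a ball around $x$ whose radius does not depend on $D$. If $D$ is small enough, we can replace its initial and final pieces by steep straight segments from and to $x$.
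\end{proof}

Let $c_0$ be a small absolute constant, to be fixed in Lemma \ref{shrink}. A \emph{hole} is an embedded cylinder $Q\subset\TTT$ with $C^1$ coordinates $(z,t)$, where $z\in\mathbb{C}$, $|z|\leq1$ and $0\leq t\leq1$, such that $|dz(e)|\leq c_0\,dt(e)$ for positive $e\in E^s$. Its \emph{inner half} is $\{|z|<1/2,\ 0<t<1\}$. A \emph{foliation with holes} $Q_1,\dots,Q_N$ is a foliation transverse to $E^s$, defined outside the inner halves of these pairwise disjoint holes, with two properties. The top and the bottom of each hole lie in leaves, and on the rest of each hole the leaves satisfy $dt=\omega\cdot dz$ with $|\omega|\leq1$.

Holes arise as follows. Take affine coordinates $(z,s)$ \emph{adapted} to a point, meaning that there $E^{cu}=\{ds=0\}$ and $E^s=\R\partial_s$. Consider a small cylinder
\begin{equation}\label{cylinder}
\{|z|\leq\delta,\ T^-(z)\leq s\leq T^+(z)\},\qquad \delta/10\leq T^+-T^-\leq100\delta,
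\end{equation}
whose top and bottom lie in leaves. Suppose that on it $E^s$ is sufficiently close to vertical and the leaves are sufficiently close to horizontal. Then the coordinates $z/\delta$ and $(s-T^-)/(T^+-T^-)$ satisfy both inequalities above.

\begin{lemma}\label{existence}
There exists a foliation with holes.
\end{lemma}

\begin{proof}
Fix a small $\kappa>0$. Cover $\TTT$ by closed balls $B_1,\dots,B_k$ of equal radius, so small that the splitting varies by less than $\kappa$ on each $2B_j$. We can keep the multiplicity of the cover $\{2B_j\}$ bounded independently of $\kappa$. We start from a smooth plane field of slope at most $\kappa$ and modify it in $2B_1,2B_2,\dots$ in turn. Each modification multiplies the local bound on the slope by a constant independent of $\kappa$, so the slope remains $O(\kappa)$.

Suppose that we have finitely many disjoint cylinders of the form \eqref{cylinder}, with tops and bottoms tangent to the field. Suppose also that, outside their inner halves, the field is integrable on an open set $O$ containing the cylinders and $B_1,\dots,B_{j-1}$. Let $Z=\frac32B_j\setminus O$. In coordinates adapted to the center of $B_j$, the field is $ds=\omega\cdot dz$.

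Tile the $z$-plane by squares $S$ of side $\eps$. We take $\eps$ much smaller than the radius of $B_j$, and than the distance from $Z$ to the cylinders and the earlier balls. Over each $S$ place \emph{caps} $\frac32S\times J$, where $J$ runs through an $\eps$-periodic family of intervals of length $\eps/10$. By shifting these families according to the four parity classes of squares, we keep the caps $\eps/10$ apart. Multiply $\omega$ by a cutoff function which vanishes on the caps that meet $Z$ and equals $1$ outside their $\eps/30$-neighbourhoods. The field is now integrable on every cap in $\frac32B_j$ that lies near $Z$.

Let $g$ be the map of the plane that applies to each coordinate a smooth monotone function, which fixes the grid points and is locally constant outside the middle tenth of each grid interval. It preserves each $S$ and has rank at most one outside a central square of side $\eps/10$. Let $\chi$ be a cutoff function equal to $1$ within $10\eps$ of $Z$ and to $0$ beyond $20\eps$. Pull the field back by
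\[
(z,s)\mapsto\big(z+\chi(z,s)(g(z)-z),\,s\big).
\]
The derivative of this map is bounded independently of $\eps$ and $\kappa$, so the slope is still $O(\kappa)$.

A pull-back is integrable where the map has rank at most two, and also over the region where the original field is integrable. So, near $B_j$, the only new region where integrability may fail lies within $5\eps$ of $Z$, over the central squares, and between consecutive caps. Enclose each of its pieces that meets $B_j$ in a cylinder of radius $\eps/4$, whose top and bottom are integral discs inside the two caps. These cylinders can be taken disjoint from each other and from the old ones. This completes the induction. For small $\kappa$, all the cylinders are holes.
\end{proof}

\begin{lemma}\label{shrink}
Consider a foliation with holes $Q_1,\dots,Q_N$, and interior points $q_i\in Q_i$ with $|z(q_i)|<1/4$. Given $\eps>0$, for every large $n$ there is a foliation of slope at most $\eps$ on the complement of the balls $B(f^nq_i,\eps)$.
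\end{lemma}

\begin{proof}
Outside the holes we keep the given foliation, whose image under $f^n$ has slope $O(\theta^n)$. We now refill one hole $Q$, with marked point $q$. We may assume that $\eps$ is small. Let $M$ be a large number, on which the constants below do not depend. Put
\[
\|v\|_n=|Df^nv|/\mu_n,\qquad D=\{t=t(q)\},
\]
and let $B$ be the set of $y\in D$ with $d(f^ky,f^kq)\leq\eps/2$ for $0\leq k\leq n$. By \eqref{domination},
\begin{equation}\label{norms}
|Df^kv|\leq C\theta^{n-k}\mu_k\|v\|_n\qquad\text{for } v\in TD,\ 0\leq k\leq n.
\end{equation}

{\bf Claim:} For large $n$, every simple loop in $D$ that surrounds $q$ and has $\|\cdot\|_n$-length at most $M$ lies in $B$.

By \eqref{norms}, the images of the loop under $f^k$, $0\leq k\leq n$, have length tending uniformly to zero. Let $D'\ni q$ be the disc that the loop bounds. The discs $f^k(D')$ are uniformly transverse to $E^s$. If such a disc lies in a small enough ball, its diameter is at most a constant times the length of its boundary. To see this, use adapted coordinates and lift a horizontal line through any point of the disc, in both directions, until it reaches the boundary. Since $D'$ is small, induction on $k$ shows that all the $f^k(D')$ have diameter tending to zero. This proves the claim.

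Let $a=\arg(z-z(q))$. Consider a path in $D\cap\{|z|\leq1/2\}\setminus B$ with endpoints on the circle $|z|=1/2$ and with $\|\cdot\|_n$-length $l$. For large $n$, the change of $a$ along it is at most $4\pi l/M$. If the path stays in $|z|\geq2/5$, this follows from \eqref{norms} with $k=0$. Otherwise $l\geq M$. Make the path generic and erase its simple loops one at a time. The remaining arc contributes at most $2\pi$. Each loop contributes $0$ or $\pm2\pi$, and those that contribute have length greater than $M$, by the claim. The bound follows.

We can therefore extend $a$ inward from the circle by McShane's formula $\inf_{y'}\{a(y')+4\pi d_n(y',\cdot)/M\}$. Here $y'$ ranges over the lifted circle in the cyclic cover of $D\cap\{|z|\leq1/2\}\setminus B$, and $d_n$ is the path distance of $\|\cdot\|_n$. On components that do not reach the circle we use a constant. After smoothing, we obtain $\vartheta:D\setminus B\to\R/2\pi\Z$ with $|d\vartheta(v)|\leq20\|v\|_n/M$ and with $\vartheta=a$ on $|z|\geq3/5$.

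For large $n$, the projection $\pi_n$ onto $D$ along $Y_n$ is defined on $Q\cap\{|z|\leq9/10\}$ and changes $z$ by at most $2c_0$. Its conjugate by $f^n$ is a projection along short segments of $Y$ onto a surface of small slope, so it has bounded derivative. Also, $\mu_n\circ\pi_n/\mu_n$ is bounded above and below, because $\mu$ is smooth and the segments shrink exponentially up to time $n$. Hence $|d(\vartheta\circ\pi_n)(v)|\leq C\|v\|_n/M$.

On $7/10\leq|z|\leq8/10$, the functions $\vartheta\circ\pi_n$ and $\arg z$ differ by less than $\pi/2$. Interpolating there, we get an angle function $\Theta$ on $Q\setminus\pi_n^{-1}(B)$ that equals $\arg z$ near the side of $Q$. Let $\varrho:[0,1]\to[1/2,1]$ be smooth, constant near $0$ and equal to the identity on $[8/10,1]$. Put $R=\varrho(|z|)e^{i\Theta}$. Then
\[
|dR(v)|\leq K|dz(v)|+C\|v\|_n/M
\]
for an absolute constant $K$. We fix $c_0\leq\min\{1/(2K),1/100\}$.

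Pull back the foliation of $Q\cap\{|z|\geq1/2\}$ by the map $(R,t)$. This map is the identity near the side and preserves the top and the bottom, so the result fits with the foliation outside $Q$. It is defined by the form $\xi=dt-\omega(R,t)\cdot dR$. For $e\in E^s$ with $dt(e)=1$ and for $w\in E^{cu}$, we have
\[
\xi(e)\geq1-Kc_0-C/M\geq1/4,\qquad|\xi(w)|\leq C(\theta^n+1/M)\|w\|_n.
\]
So $\xi$ is non-singular. Since $|Df^ne|\leq C\mu_n$, the image of $\ker\xi$ under $Df^n$ has slope at most $C(\theta^n+1/M)$, which is less than $\eps$ for large $M$ and $n$. Finally, $f^n(\pi_n^{-1}(B))\subset B(f^nq,\eps)$.
\end{proof}

\begin{lemma}\label{anywhere}
There is $N$ such that, for any distinct $p_1,\dots,p_N\in\TTT$ and any $\eps>0$, there is a foliation of slope at most $\eps$ on the complement of the balls $B(p_i,\eps)$.
\end{lemma}

\begin{proof}
Let $N$ be the number of holes given by Lemma \ref{existence}. Let $\cP$ be the set of $N$-tuples of distinct points for which the conclusion holds for every $\eps$. It is closed in the connected space of all $N$-tuples of distinct points.

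A tuple $(q_i)$ as in Lemma \ref{shrink} belongs to $\cP$ if it is recurrent under $f\times\dots\times f$. Recurrent tuples are dense by Poincar\'e's theorem, so every tuple as in Lemma \ref{shrink} belongs to $\cP$. In particular $\cP\neq\emptyset$.

Now let $(p_i)\in\cP$. Choose a small $\delta$, and a foliation corresponding to some $\eps\ll\delta$. In coordinates adapted to $p_i$ and centered there, the leaves through $(0,\pm\delta)$ contain graphs over $|z|\leq\delta$. These bound a hole \eqref{cylinder} centered at $p_i$. By the previous paragraph, all tuples near $(p_i)$ belong to $\cP$. So $\cP$ is also open.
\end{proof}

\begin{proposition}\label{noloop}
There is no closed rising curve in $\RRR$.
\end{proposition}

\begin{proof}
Suppose that $\gamma$ is one. We may take it smooth and embedded. Choose a ball containing $\gamma$, and an integer translate $\gamma'$ of $\gamma$ that misses this ball. Pass to a cover $\RRR/k\ZZZ$ in which a larger ball, containing both, embeds. The preceding lemmas apply to the lift of $f$ to this cover.

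Let $V$ be a thin tube around $\gamma'$, so that $\partial V$ is a union of closed rising curves. Apply Lemma \ref{anywhere} with all the points $p_i$ on $\gamma'$. For small $\eps$ we get a foliation of the complement of the interior of $V$, which is transverse to $\gamma$ and to the curves that fill $\partial V$. Double it along $\partial V$. In the double, $\gamma$ is a null-homotopic closed transversal, so by Theorem \ref{novikov} there is a Reeb component.

The boundary $T$ of this component is a separating torus leaf, and it meets no closed transversal. So it misses $\partial V$, and it gives a separating surface of slope less than $1$ in $\RRR/k\ZZZ$. All steep curves cross $T$ in the same direction. This contradicts Lemma \ref{steep}.
\end{proof}

\section{Proof of Theorem \ref{coherent}}

For $x,y\in\RRR$, write $x\prec y$ if there is a rising curve from $x$ to $y$. This relation is open and transitive, and it is invariant under $f^{\pm1}$ and under integer translations. By Lemma \ref{steep}, each point of $\TTT$ has a neighbourhood in which any two points are joined by a rising curve. Since $\TTT$ is connected and compact, it follows that
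\begin{equation}\label{connect}
\text{for all } x,y \text{ there is } w\in\ZZZ \text{ with } y\prec x+w \text{ and } |x+w-y|\leq C.
\end{equation}

We argue with homology directions, in the spirit of Sullivan \cite{Su}. The set $\Gamma(x)=\{w\in\ZZZ:x\prec x+w\}$ is a non-empty semigroup. By Proposition \ref{noloop} it does not contain $0$, so it lies in a closed half-space. Thus the closed convex cone $\mathcal K$ of linear functionals that are non-negative on $\Gamma(x)$ is not $\{0\}$.

By \eqref{connect}, each $\Gamma(y)$ contains a translate of $\Gamma(x)$. Hence $\mathcal K$ does not depend on $x$, and so it is invariant under $A$. It contains no line, because $\mathcal K\cap-\mathcal K$ is a proper rational invariant subspace. By Brouwer's theorem there is a non-zero $\ell\in\mathcal K$ with $\ell\circ A=\lambda_0\ell$ and $\lambda_0>0$. Put $L=\ell\circ H$.

\begin{lemma}
If $x\prec y$, then $L(x)<L(y)$.
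\end{lemma}

\begin{proof}
The vector $w$ in \eqref{connect} belongs to $\Gamma(x)$, so $L(y)-L(x)\geq-C$. Applying this to $f^nx\prec f^ny$ gives $\lambda_0^n(L(y)-L(x))\geq-C$ for all $n\in\Z$. Since $\lambda_0\neq1$, we get $L(x)\leq L(y)$.

If equality holds, then $L$ is constant on the non-empty open set $\{p:x\prec p\prec y\}$. It is then constant on a stable segment and, iterating backward, on arbitrarily long stable segments. On a long enough segment we find a point $a$ and a later point $b$, at leaf distance at least $2$ from each other and from the ends, whose projections to $\TTT$ are very close. Then $a^-\prec b-w\prec a^+$ for some $w\in\ZZZ$, where $a^\pm$ are the points of the segment at distance $1$ from $a$. Hence $L(b-w)=L(b)$, and $w=0$ by \eqref{liouville}. But then $b\prec a^+\prec b$, contrary to Proposition \ref{noloop}.
\end{proof}

By compactness, $L$ increases by a definite amount along each stable segment of unit length. So $L$ maps every stable leaf homeomorphically onto $\R$, and $\lambda_0<1$. The level sets of $L$ are therefore the leaves of a topological foliation, and each meets each stable leaf once. No two points of a level set are joined by a rising segment, so its short secants converge to $E^{cu}$. Thus the level sets are $C^1$ surfaces tangent to $E^{cu}$. They are permuted by $f$ and by integer translations. This proves Theorem \ref{coherent}. \qed

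\section{Invariant saturated sets}

Let $\varphi_t$ be the continuous flow along stable leaves defined by $L\circ\varphi_t=L+t$. Let $P=\ker\ell$, and let $v$ satisfy $Av=\lambda_0v$ and $\ell(v)=1$. Write
\[
H(\varphi_tx)-H(x)=tv+\beta_t(x),\qquad\beta_t(x)\in P.
\]
Then $\beta$ is a continuous cocycle over the flow on $\TTT$, and $\beta_{\lambda_0t}\circ f=A\beta_t$. We claim that
\begin{equation}\label{sublinear}
\sup_x|\beta_t(x)|=o(|t|)\qquad\text{as } |t|\to\infty.
\end{equation}
Let $\phi$ be a complex eigenfunctional of $A|_P$, with eigenvalue $\lambda$. The function $b(t)=\sup_x|\phi(\beta_t(x))|$ is even and subadditive, and $b(\lambda_0t)=|\lambda|b(t)$. The eigenvalues are simple and the real ones are positive, while a complex pair would have modulus greater than $1$. So $|\lambda|\neq\lambda_0$, and the limit of $b(t)/t$ is zero.

The next lemma is the intersection argument of \cite{AG}, with a sublinear error in place of a bounded one.

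\begin{lemma}\label{intersection}
Let $w,w',v$ be a basis of $\RRR$. Let $\gamma,\gamma':\R\to\RRR$ be continuous, with $\gamma(a)-aw$ and $\gamma'(b)-bw'$ bounded. Then some stable leaf meets both $\gamma$ and $\gamma'$.
\end{lemma}

\begin{proof}
By \eqref{sublinear}, the map $(a,b,t)\mapsto\varphi_t(\gamma'(b))-\gamma(a)$ differs from a linear isomorphism by $o(|(a,b,t)|)$. It has non-zero degree on large spheres, so it vanishes somewhere.
\end{proof}

\begin{proposition}\label{classes}
Consider a family of pairwise disjoint, measurable, path connected and saturated subsets of $\RRR$, which is permuted by $f$ and by integer translations. At most one member of the family has positive measure.
\end{proposition}

\begin{proof}
Let $\Omega$ be a member of positive measure, and let $\Sigma\subset\ZZZ$ be its stabilizer. By recurrence in $\TTT$, we have $f^k(\Omega)=\Omega+w$ for some $k\geq1$ and $w\in\ZZZ$. So $A^k\Sigma=\Sigma$, and $\Sigma$ has rank $0$ or $3$.

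Suppose that $\Sigma=\{0\}$. Then $\Omega$ has finite measure, so almost all of its points are recurrent under $f^k-w$. Now $H$ semiconjugates this map to the affine hyperbolic map $A^k-w$, which has only one recurrent point. Thus $H$ is constant almost everywhere on $\Omega$. This is impossible, since the level sets of $L$ have measure zero.

So $\Sigma$ has rank $3$, and $\Omega$ contains a periodic path in every rational direction. By Lemma \ref{intersection}, any two members of positive measure meet.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transitive}]
If $f$ is not transitive, there are two disjoint non-empty invariant open sets that are saturated. This is \cite[Lemmas 4.1 and 4.2]{AG}, where only $C^1$ regularity is used. The connected components of their lifts contradict Proposition \ref{classes}.
\end{proof}

\section{Accessibility classes}

In this section $f$ is $C^2$. Let $\cR$ be an invariant Borel set of full measure, consisting of Lyapunov regular points. Two points of $\RRR$ are in the same \emph{class} if they are joined by a finite chain of stable leaves and of manifolds $W^\pm(x)$ with $x\in\cR$.

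\begin{proposition}\label{accessible}
For every such $\cR$, one class has full measure.
\end{proposition}

The classes are analytic sets, so they are measurable. By Proposition \ref{classes}, at most one has positive measure. Let $Z$ be the union of the null classes. It is an invariant set, and we suppose, for a contradiction, that $m(Z)>0$. Nearby points of a hyperbolic Pesin block lie in the same class, so $\lambda^c=0$ almost everywhere on $Z$. At these points $W^-=W^s$, and $W^+$ is a curve contained in a level set of $L$.

\begin{lemma}\label{integrable}
For almost every $x\in Z$, both halves of $W^+(x)$ are unbounded. Moreover, every compact path that starts at $x$ and stays in the class of $x$ and in the level set of $L$ through $x$ is contained in a compact arc of $W^+(x)$.
\end{lemma}

\begin{proof}
Suppose that, on a set of positive measure, $H$ is constant near $x$ in $W^+(x)$. By recurrence, it is then constant on all of $W^+(x)$ for almost every such $x$. By Theorem \ref{pinsker}, the map of $\TTT$ induced by $H$ is essentially constant on the stable leaves of these points. This contradicts the strict monotonicity of $L$.

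By absolute continuity, then, the $H$-image of each half of almost every $W^+(x)$ has positive diameter. In a suitable norm, $f$ multiplies these diameters by a factor greater than $1$. By recurrence they are infinite.

Let $\Pi$ be the level set through $x$, and let $\zeta$ be a path as in the statement. Choose a compact arc $I\subset W^+(x)$ around $x$ whose endpoints are not on $\zeta$. Suppose that $\zeta\not\subset I$. Then there is a thin rectangle $T\subset\Pi$, with horizontal midline $I$, such that an initial part of $\zeta$ stays inside $T$ and ends at a point $y\notin I$. Say that $y$ is above $I$.

Almost every $x$ is a density point of a subset of $\cR$ whose points $x'$ lie on arcs $I(x')\subset W^+(x')$ that converge in $C^1$, as $x'\to x$, to an arc slightly longer than $I$. (Take an iterate of a Pesin block.) Consider those $x'$ near $x$ that lie on the upper side of the plane $x+E^s(x)+T_xI$, at distance at least $|x'-x|/2$ from it. They form a set of positive measure.

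Project $I(x')$ to $\Pi$ along stable leaves. The projection crosses $T$ from left to right, and it passes below $y$ because it is close to $I$. Near $x$, the arc is almost parallel to $T_xI$ and the stable leaves are almost parallel to $E^s(x)$, so the projection passes above $x$. It therefore meets $\zeta$. All these $x'$ thus belong to the class of $x$, which is a contradiction.
\end{proof}

Call $x\in Z\cap\cR$ \emph{good} if Lemma \ref{integrable} holds at $x$. If $x$ and $x'$ are good and in the same class, then some $\varphi_t$ maps $W^+(x)$ homeomorphically onto $W^+(x')$.

\begin{lemma}\label{straight}
There are a real eigenfunctional $\phi$ of $A$ and an invariant set $Z'\subset Z$ of positive measure such that $\Phi=\phi\circ H$ is constant on $W^s(x)$ and on $W^+(x)$ for every $x\in Z'$.
\end{lemma}

\begin{proof}
Suppose first that $A|_P$ has eigenvalues $\lambda_1<1<\lambda_2$. For almost every $x\in Z$, the point $\varphi_tx$ is good for a dense set of $t$. For these $t$, and for $y\in W^+(x)$, we have $\varphi_ty\in W^+(\varphi_tx)$. Hence $\beta_t(y)-\beta_t(x)$ lies in the unstable space of $A$. It also lies in the stable space, so it vanishes. By continuity, every $\beta_t$ is constant on $W^+(x)$.

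By Theorem \ref{pinsker} and continuity, every $\beta_t$ is then constant on $W^s(x)$, for almost every $x\in Z$. So $\beta_t(x)$ is additive in $t$, and it vanishes by \eqref{sublinear}. The eigenfunctional of $\lambda_1$ has the required property.

In the remaining case, $P$ is the unstable space of $A$ and $\beta=0$. For a linear functional $\psi$ and $\rho>0$, let $M_{\psi,\rho}(x)$ be the supremum of $\psi(Hy-Hx)$ as $y$ ranges over the component of $x$ in $\{y\in W^+(x):|Hy-Hx|<\rho\}$. This function takes the same value at any two good points of a stable leaf. By Theorem \ref{pinsker}, for almost every $x\in Z$ and all rational $\psi$ and $\rho$, it is constant on a dense subset of $W^+(x)$.

It follows that $\psi\circ H$ is monotone along $W^+(x)$. Otherwise, after changing the sign of $\psi$ if necessary, there is an arc on which it attains its maximum at an interior point $y_0$ but at neither endpoint. For small $\rho$ we have $M_{\psi,\rho}(y)\to0$ as $y\to y_0$, so the constant value of $M_{\psi,\rho}$ is $0$. Then $\psi\circ H$ takes equal values at any two nearby points of the dense subset. So it is constant, which is absurd.

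Since every rational $\psi\circ H$ is monotone, $H$ maps $W^+(x)$ monotonically onto a line, with direction $e(x)\in P$. If $e(x)$ were not an eigenvector, Lemma \ref{intersection} would put $W^+(x)$ and $W^+(fx)$ in the same class. One would then be the image of the other under some $\varphi_t$, and $e(x)$ would be parallel to $Ae(x)$ after all. So $e(x)$ is an eigenvector, and on an invariant set of positive measure it is a fixed eigenvector $e$. Take $\phi$ vanishing on $v$ and $e$.
\end{proof}

We finish with a counting argument. Similar uses of the arithmetic of $A$ appear in \cite{EL} and \cite{GS}.

\begin{proof}[Proof of Proposition \ref{accessible}]
Write $\phi\circ A=\lambda\phi$. We first show that for every $k$ there is a set $K\subset Z'$ of positive measure such that
\begin{equation}\label{flat}
|\Phi(x)-\Phi(y)|\leq C|x-y|^k\qquad\text{for } x,y\in K\cap[0,1]^3.
\end{equation}

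Suppose that $\lambda>1$, and let $\tau>0$. Since $\lambda^c=0$, Lyapunov charts provide a Pesin block $K$ with the following property (see \cite[Section 2]{LY}). Each $x\in K$ lies on a center-stable disc of uniform size, and points of this disc within $ce^{-\tau n}$ of $x$ stay within distance $1$ of the orbit of $x$ for $n$ iterates. For $y\in K$ near $x$, the curve $W^+(y)$ meets the disc at a point $y'$ with $|y'-x|\leq C|y-x|$. If $|y'-x|\leq ce^{-\tau n}$, then
\[
|\Phi(y)-\Phi(x)|=\lambda^{-n}|\Phi(f^ny')-\Phi(f^nx)|\leq C\lambda^{-n}.
\]
This gives \eqref{flat} when $\tau$ is small. If $\lambda<1$, argue in the same way with $f^{-1}$, a center-unstable disc and $W^s(y)$.

Fix $\eps>0$ with $e^{6\eps}\max\mu<1$, and divide $[0,1]^3$ into $O(e^{3\eps n})$ cubes of side at most $e^{-\eps n}$. Consider points $x,y\in K\cap[0,1]^3$ with $f^nx=y+a$ and $a\in\ZZZ$. We have
\[
\phi(a)=\lambda^n\Phi(x)-\Phi(y),\qquad|a|\leq C\|A\|^n.
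\]
Take $k$ large. By \eqref{flat} and \eqref{liouville}, for large $n$ the vector $a$ is determined by the cubes that contain $x$ and $y$. So only $O(e^{6\eps n})$ vectors $a$ occur.

For a given $a$, the point $y+a$ lies in $f^n([0,1]^3)$. This set meets each stable leaf within a segment of length $O((\max\mu)^n)$. By absolute continuity, the corresponding points $y$ have measure $O((\max\mu)^n)$. Hence $m(K\cap f^nK)\to0$ in $\TTT$. This contradicts the ergodic theorem.
\end{proof}

\section{Density points}

Let $f$, $r$ and $\alpha$ be as in Theorem \ref{ergodic}. Fix $\eps<\alpha$ with $\eps(r-1)>3$. Fix also $\eta>0$, smaller than $\eps/(3+\eps)$ and than a H\"older exponent of $E^{cu}$. For a point $p$, put
\[
\nu_n=\|Df^n|_{E^s(p)}\|,\qquad\rho_n=\nu_n^{1+\eps}.
\]
Let $X$ be a measurable saturated set. We write $p\in X^*$ if, for every $b>0$, the proportion of $f^n(X)$ in the flat disc of radius $b\rho_n$, centered at $f^np$ and parallel to $E^{cu}(f^np)$, tends to $1$. Clearly $(fX)^*=f(X^*)$, and $X^*$ is disjoint from $(\TTT\setminus X)^*$.

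\begin{lemma}\label{sdensity}
The set $X^*$ is saturated.
\end{lemma}

\begin{proof}
Let $q\in W^s(p)$. By bounded distortion, the numbers $\nu_n$ at $p$ and at $q$ are comparable, and $f^np$ and $f^nq$ are joined by a stable segment of length $O(\nu_n)$. Within distance $O(\nu_n)$ of this segment, $E^s$ varies by $O(\nu_n^\alpha)$. So the stable holonomy between the two discs differs from the translation taking $f^nq$ to $f^np$ by $O(\nu_n^{1+\alpha})+o(\rho_n)=o(\rho_n)$. It has bounded Jacobian and preserves $f^n(X)$.
\end{proof}

Say that $X$ is \emph{laminated at $p$} if there are $C^r$ coordinates $(u,G,S)$ centered at $p$, with $\ker dS=E^{cu}$ at $p$, and a measurable family of disjoint $C^1$ curves
\[
u\mapsto(u,\gamma_z(u)),\qquad|u|\leq u_0,\qquad\gamma_z(0)=z\in\Lambda\subset\R^2,
\]
with the following properties. Here $R_t=\{|G|\leq t,\ |S|\leq t^{1+\eta}\}$.
\begin{itemize}
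\item[(a)] $|\gamma_z'|\leq Ct$ for $z\in\Lambda\cap R_t$ and small $t$.
\item[(b)] The maps $z\mapsto\gamma_z(u)$ are absolutely continuous, with Jacobian tending uniformly to $1$ as $u\to0$. Almost every point in the union of the curves belongs to $X$.
\item[(c)] The proportion of $\Lambda$ in $R_t$ tends to $1$ as $t\to0$.
\end{itemize}

The next lemma takes the place of center bunching. It assumes nothing about the forward orbit of $p$.

\begin{lemma}\label{polynomial}
If $X$ is laminated at $p$, then $p\in X^*$.
\end{lemma}

\begin{proof}
Put $p_n=f^np$ and $F_n(y)=f^{-n}(p_n+\nu_ny)$. Up to a translation, $F_n$ is the composition of the maps
\[
y\mapsto\nu_{k-1}^{-1}\big(f^{-1}(p_k+\nu_ky)-p_{k-1}\big),\qquad1\leq k\leq n.
\]
Their linear parts have norm $1$ for the norms $|y^s|+|y^{cu}|$. Their derivatives of orders $2$ to $r$ are $O(\nu_k)$, which is summable. So the maps $F_n$ are uniformly $C^r$ on a fixed ball around $0$.

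The derivative $DF_n(0)$ is isometric on $E^s(p_n)$. On $E^{cu}(p_n)$ it multiplies lengths by at least $c\nu_n^3$, since volume preservation and domination give $\|Df^n|_{E^{cu}(p)}\|\leq C\nu_n^{-2}$. Let $w\in\R^2$ be the component of $y$ in $E^{cu}(p_n)$. Then $w$ and $S\circ F_n$ are uniformly $C^r$ coordinates near $0$. In them, $u\circ F_n$ and $G\circ F_n$ become functions $U_n(w,S)$ and $G_n(w,S)$, uniformly $C^r$ and vanishing at $0$, with $|\partial_wG_n(0)|\geq c\nu_n^3$.

Fix $b>0$, and put
\[
h=b\nu_n^\eps,\qquad t=\sup_{|w|\leq h}|G_n(w,0)|,\qquad t'=t^{1+\eta}.
\]
On the unit disc, $G_n(hw,0)$ is within $O(h^r)$, in $C^1$, of a polynomial of degree less than $r$. This polynomial has norm at least $ch\nu_n^3$, and $h^r=o(h\nu_n^3)$ by the choice of $\eps$. Hence $ch\nu_n^3\leq t\leq Ch$, and $h/t^\eta\to0$ by the choice of $\eta$.

On the cylinder $\{|w|\leq1,\ |s|\leq1\}$ consider
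\[
g_n(w,s)=G_n(hw,t's)/t,\qquad u_n(w,s)=U_n(hw,t's).
\]
The $C^1$ norm of $u_n$ is $O(h)$, and $g_n(w,s)-g_n(w,0)$ tends to zero in $C^1$. So every subsequence has a further subsequence along which $g_n$ converges in $C^1$ to a polynomial $g(w)$, with $g(0)=0$ and $\sup|g|=1$. In particular, $dg\neq0$ almost everywhere.

Let $z=(tz_1,t'z_2)\in\Lambda$ with $|z_1|,|z_2|\leq2$. In the cylinder, the curve $\gamma_z=(\gamma_z^G,\gamma_z^S)$ is the common zero set of
\[
a_1=g_n-\gamma_z^G(u_n)/t\qquad\text{and}\qquad a_2=s-\gamma_z^S(u_n)/t'.
\]
By (a), the subtracted terms are within $O(ht/t')=o(1)$, in $C^1$, of the constants $z_1$ and $z_2$.

Let $J_n$ be the Jacobian of $(w,s)\mapsto(u,G,S)$. Since $f$ preserves volume, $J_n/J_n(0)\to1$ uniformly. We have $du\wedge da_1\wedge da_2=(tt')^{-1}du\wedge dG\wedge dS$. So, along the curve,
\[
|du|=\frac{|J_n|}{tt'}\,\frac{dl}{|da_1\wedge da_2|},
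\]
where $dl$ is arc length in the cylinder. Let $\psi\geq0$ be continuous, with compact support in the part of the open cylinder where $dg\neq0$. Let $X_n$ be the preimage of $X$ in the cylinder, and let $\Lambda_n$ be the set of pairs $(z_1,z_2)$ above. By (b),
\[
\int_{X_n}\psi\,dw\,ds\geq(1-o(1))\int_{\Lambda_n}\int_{a_1=a_2=0}\frac{\psi\,dl}{|da_1\wedge da_2|}\,dz_1\,dz_2.
\]
The inner integral converges, uniformly in $(z_1,z_2)$, to the integral of $\psi/|dg|$ over $\{g=z_1,\ s=z_2\}$. By (c) and the coarea formula, the right hand side tends to $\int\psi$. Thus the proportion of $X_n$ in the cylinder tends to $1$.

By Fubini's theorem, the same holds in suitable slices $s=s_n$. Near $p_n$, such a slice is a graph over the flat disc of radius $b\rho_n$, with slope $o(1)$ and height $o(\rho_n)$. Stable holonomy transfers the conclusion to the flat disc.
\end{proof}

\begin{lemma}\label{pesin}
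Let $X$ be a saturated set that belongs to the Pinsker $\sigma$-algebra. For almost every $x\in X$, both $W^+(x)$ and $W^-(x)$ are contained in $X^*$.
\end{lemma}

\begin{proof}
By Theorem \ref{pinsker} and absolute continuity, almost every point of $W^\pm(x)$ belongs to $X$, for almost every $x\in X$. By recurrence, and because the iterates of $X$ satisfy the same hypothesis, it is enough to treat the local manifolds of a Pesin block.

If $\lambda^c>0$, then $W^+(x)$ is transverse to $E^s$. So $X$ has full measure near each point of $W^+(x)$, and these points belong to $X^*$. If $\lambda^c\geq0$, the assertion about $W^-(x)=W^s(x)$ follows from the one about $W^+(x)$ and Lemma \ref{sdensity}. In the two remaining cases we show that $X$ is laminated at every point of the local manifold, and Lemma \ref{polynomial} applies.

\emph{Unstable curves, when $\lambda^c\leq0$.} Take a small piece of a Pesin block on which the exponents are nearly constant. Put $\chi=\lambda^u+\lambda^c>0$, and let $\tau\ll\eta\chi$. The local unstable curves are graphs over a linear coordinate $u$. Let $\cW$ be the union of those that lie almost entirely in $X$, and let $E^u$ denote their tangent direction.

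For nearby points $y$ and $y'$, let $\sigma(y,y')$ be the length of the stable segment from $y'$ to the level set of $L$ through $y$. Put
\[
\delta(y,y')=\max\{|y-y'|,\ \sigma(y,y')^{1/(1+\eta)}\}.
\]
We first prove that
\begin{equation}\label{lipschitz}
\angle(E^u(y),E^u(y'))\leq C\delta(y,y')\qquad\text{for } y,y'\in\cW.
\end{equation}

Let $\xi$ be a unit covector annihilating $E^u(y)$, and let $e\in E^u(y')$ be a unit vector. Let $\xi_j$ and $e_j$ be their pull-backs to $f^{-j}y$ and $f^{-j}y'$. Put $t=\delta(y,y')$ and $d_j=d(f^{-j}y,f^{-j}y')$. The usual estimates on a Pesin block give
\begin{gather*}
|\xi_j|\leq Ce^{j(\lambda^c+\tau)},\qquad|e_j|\leq Ce^{-j(\lambda^u-\tau)},\\
d_j\leq Cte^{j(\tau-\lambda^c)}+C\min\{1,\ t^{1+\eta}e^{j(\chi+\tau)}\}.
\end{gather*}
For the last one, go from $y$ to $y'$ first within the center-unstable leaf and then along the stable leaf. Since $Df$ is Lipschitz, $|\xi_j(e_j)-\xi_{j+1}(e_{j+1})|\leq C|\xi_j||e_{j+1}|d_{j+1}$. Also $\xi_j(e_j)\to0$. Hence
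\begin{equation}\label{telescope}
|\xi(e)|\leq C\sum_je^{j(\lambda^c-\lambda^u+2\tau)}d_j.
\end{equation}
Using $\min\{1,a\}\leq a^{1/(1+\eta)}$ and $\lambda^c-\lambda^u\leq-\chi$, we find that the sum is $O(t)$. This proves \eqref{lipschitz}.

Next, let $\gamma_0$ and $\gamma$ be two of the curves, and put $\sigma(u)=\sigma(\gamma_0(u),\gamma(u))$. We claim that $\sigma(u)/\sigma(u')$ is close to $1$ when $|u-u'|$ and $\sigma(u')$ are small. Iterate the two stable segments backward until one of them has a small prescribed length. They then start at nearby points and join the same pair of level sets, so their lengths have ratio close to $1$. The backward orbits of $\gamma(u)$ and $\gamma(u')$ converge exponentially, so bounded distortion gives the claim. With \eqref{lipschitz} and Gronwall's inequality, we obtain
\begin{equation}\label{balls}
\delta(\gamma_0(u),\gamma(u))\leq(1+o(1))\,\delta(\gamma_0(u'),\gamma(u'))
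\end{equation}
as $|u-u'|$ and the distance on the right tend to zero.

The level sets of $L$ have H\"older tangent planes, with exponent greater than $\eta$. So, on each plane $\{u=\mathrm{const}\}$, the function $\delta$ is a doubling quasi-metric. Its ball of radius $t$ around $y$ is asymptotic to a rectangle of area $c(y)t^{2+\eta}$, with $c$ continuous. Lebesgue's density theorem holds for such balls \cite[Chapter I]{St}. By absolute continuity, almost every curve $\gamma_0$ meets all the planes with rational $u'$ at density points of $\cW$. For an arbitrary $u$, let $u'\to u$. By \eqref{balls}, and because the holonomy has Jacobian close to $1$, the point $p=\gamma_0(u)$ is also a density point.

Now choose $C^r$ coordinates $(u-u(p),G,S)$ in which $\gamma_0$ is the first axis and $\ker dS=E^{cu}$ at $p$. Scale $G$ and $S$ so that $R_t$ is asymptotic to the $\delta$-ball of radius $t$. We have just proved (c). Property (a) follows from \eqref{lipschitz} and \eqref{balls}, and (b) is absolute continuity.

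\emph{Stable discs, when $\lambda^c<0$.} Repeat the derivation of \eqref{telescope} in forward time. Take $\xi$ annihilating the tangent plane of the local stable disc through $y$, and $e$ tangent to the disc through $y'$. Now $d_j\leq Ce^{j(\lambda^u+\tau)}|y-y'|$. If $3\tau<|\lambda^c|$, we get $|\xi(e)|\leq C|y-y'|$. So the tangent planes of the discs of a Pesin block form a Lipschitz family.

The holonomies between transverse curves are therefore bi-Lipschitz, and they preserve density points. Hence almost every disc meets every transverse curve at a density point of the set of discs that lie almost entirely in $X$. Given a point $p$ on such a disc, choose $C^r$ coordinates in which this disc is $\{G=0\}$ and $\ker dS=E^{cu}$ at $p$. The other discs are graphs $G=\psi(u,S)$, and any two of them satisfy $|d\psi-d\psi'|\leq C|\psi-\psi'|$. By Gronwall's inequality, their intersections with the surfaces $\{S=\mathrm{const}\}$ satisfy (a), (b) and (c).
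\end{proof}

\section{Proof of Theorem \ref{ergodic}}

Let $X$ belong to the Pinsker $\sigma$-algebra. By Theorem \ref{pinsker} we may assume that $X$, and hence its complement $X'$, is saturated. By Lemma \ref{pesin}, there is an invariant Borel set $\cR$ of full measure such that $W^+(x)\cup W^-(x)$ lies in $X^*$ when $x\in\cR\cap X$, and in $(X')^*$ when $x\in\cR\cap X'$.

The sets $X^*$ and $(X')^*$ are disjoint, and they are saturated by Lemma \ref{sdensity}. So no class defined by $\cR$ meets both $\cR\cap X$ and $\cR\cap X'$. By Proposition \ref{accessible}, one class has full measure. Hence $m(X)$ is $0$ or $1$. The Pinsker $\sigma$-algebra is therefore trivial, so $f$ has the Kolmogorov property and, in particular, is ergodic. \qed

\end{document}
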